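\documentclass{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb{R}}
\newcommand\CI{\mathcal{C}^\infty}
\newcommand\CIc{\mathcal{C}^\infty_c}
\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\newcommand\Op{\operatorname{Op}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Ran{\operatorname{Ran}}
\newcommand\ep{\epsilon}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Quantum channels at hyperbolic sets]
{Quantum channels at hyperbolic sets and asymptotic completeness for
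Schr\"odinger operators of order zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Schr\"odinger operator whose metric, magnetic and electric coefficients
are symbols of order zero, the classical motion at infinity is a dissipative
flow, which may be chaotic. When the recurrent set of this flow consists of
nondegenerate radial points, the work of Hassell, Melrose and Vasy and of
Herbst and Skibsted shows that quantum states concentrate only at the stable
ones. We consider general hyperbolic sets.

In dimension at most three, a basic set is shown to carry a quantum channel if
and only if it is an attractor, that is, if and only if its classical basin has
positive Liouville measure. Asymptotic completeness follows for Axiom~A flows:
the continuous spectral subspace is an orthogonal sum of nonzero subspaces, one
for each attractor. In every dimension greater than three the correspondence
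fails. There is then a Laplacian with a quantum channel on a hyperbolic set
whose classical basin is null. The main estimate uses the fractal uncertainty
principle and requires no pressure or non-resonance condition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the behaviour as $t\to+\infty$ of $\psi(t)=e^{-itH}\psi$
when none of the coefficients of $H$ decays at infinity. The setting is a
compact manifold with boundary, $X$, of dimension $n$, and the operator
\begin{equation}\label{H}
H=(d+iA)^*(d+iA)+V
\end{equation}
on its interior. Here $V\in\CI(X)$ is real, $A$ is a real smooth section of the
scattering cotangent bundle, and the adjoint is taken with respect to any smooth
positive definite metric $g$ on the scattering tangent bundle. Thus, if $1/r$ is
a boundary defining function and $y$ denotes coordinates on $\partial X$, the
coefficients of $g$ and $A$ in the frame $dr$, $r\,dy$ are smooth functions of
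$(1/r,y)$. On $\RR^n$ this says that all coefficients are classical symbols of
order zero. The operators of Hassell, Melrose and Vasy \cite{HMV2} are those for
which $A=0$ and $g$ is asymptotically conic.

Microlocally, the long-time behaviour is governed by a flow at infinity. Let
$M=T^*((0,\infty)\times\partial X)$, with canonical coordinates $(r,y,\xi,\eta)$
and symplectic form $\omega$. Freezing the coefficients at $1/r=0$ gives a symbol
$p$ on $M$ which is a function of $(y,\xi,\eta/r)$. It is invariant under the
dilations generated by $r\partial_r+\eta\partial_\eta$. If a classical trajectory
is dilated by $1/t$ at time $t$, and $s=\log t$ is used as time, it becomes an
integral curve of
\[
Z=H_p-(r\partial_r+\eta\partial_\eta).
\]
The flow $\Phi^s$ of $Z$ preserves $p$ and contracts $\omega$. Its fixed points
are the outgoing radial points. For $a\in\CIc(M)$, let $\Op_t(a)$ be a symmetric
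semiclassical quantization of $a$ with Planck constant $1/t$, conjugated by the
dilation by $t$. On $\RR^n$ it is $a^w(x/t,D_x)$.

\begin{Def}\label{def:channel}
A compact invariant set $K\subset M$ \emph{carries a quantum channel} if for each
neighbourhood $\cO$ of $K$ there are $0\ne\psi\in L^2$ and $\chi\in\CIc(\cO)$ with
\[
\int^\infty\|(1-\Op_t(\chi))\psi(t)\|^2\,\frac{dt}t<\infty .
\]
\end{Def}

An integrated condition of this type is part of the definition of a channel used
by Herbst and Skibsted \cite[(1.9)]{HS2}. The question is whether the sets which
carry quantum channels are those which attract a set of classical trajectories
of positive measure.

For the operators of \cite{HMV2} the flow is gradient-like. For general
operators \eqref{H} it can be chaotic once $n\geq3$. As an example take
$\partial X=\mathbb T^2$, $E>0$ and
\[
p=(\xi+\eta_1/r)^2+(\eta_1^2+\delta^{-2}\eta_2^2)/r^2+\delta^2V_1(y).
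\]
Rescale $\eta$ by $\delta^2$ and let $\delta\to0$. The flow on $p=E$ converges to
an extension, with contracting fibres, of
\[
\dot y_1=1,\qquad \ddot y_2+\dot y_2=-\partial_{y_2}V_1/2E .
\]
So every horseshoe of a periodically forced damped pendulum occurs at infinity
for some operator \eqref{H} in dimension three.

\subsection{Previous results}

Herbst \cite{He} proved that, for potentials homogeneous of degree zero, states
concentrate in the critical directions of the potential. When these are
nondegenerate only the local minima carry states. This was shown by Herbst and
Skibsted \cite{HS2}, and by Hassell, Melrose and Vasy \cite{HMV1,HMV2} as a
consequence of a complete description of the generalized eigenfunctions. For
asymptotic completeness in this case see also \cite{ACH,HS1}.

In \cite{HS2} the absence of quantum states in unstable classical channels is put
forward as a general principle for Hamiltonians of order zero. It is proved there
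at hyperbolic fixed points satisfying a non-resonance condition. Planar magnetic
fields are treated in \cite{CHS}. The parallel theory for pseudodifferential
operators of order zero on closed manifolds is due to Colin de Verdi\`ere and
Saint-Raymond \cite{CS,CdV}. None of these papers decides which chaotic invariant
sets carry states, and we know of no result that does.

Chaotic trapping has been studied extensively with a fixed Planck constant.
Nonnenmacher and Zworski \cite{NZ} obtained decay under a pressure condition.
Bourgain and Dyatlov \cite{BD} removed that condition for hyperbolic surfaces by
proving the fractal uncertainty principle. It was applied with variable expansion
rates by Dyatlov, Jin and Nonnenmacher \cite{DJN} and by Vacossin \cite{Va}. The
idea of applying it along the most expanded direction alone is due to Dyatlov and
J\'ez\'equel \cite{DJ}; see also \cite{ADM}. We use all of these ideas.

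\subsection{Results and structure of the paper}

The main results are the following.
\begin{itemize}
\item If $n\le3$, a hyperbolic basic set carries a quantum channel if and only if
it is an attractor (Theorem~\ref{thm:main}). The same is true in every dimension
for closed orbits and for basic sets with one unstable direction.
\item If $n\le3$ and the flow at a non-trapping energy has hyperbolic chain
recurrent set, then the continuous spectral subspace near that energy is an
orthogonal sum of nonzero channels, one for each attractor. States in a channel
visit every part of the attractor (Theorem~\ref{thm:AC}).
\item For every $n\ge4$ there is a Laplacian with a hyperbolic basic set which
carries a quantum channel, although its classical basin has measure zero
(Theorem~\ref{thm:counter}). For $n\geq6$ there is such an operator \eqref{H} on
$\RR^n$.
\end{itemize}
Thus the principle of \cite{HS2} holds for all hyperbolic basic sets exactly in
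dimensions $n\le3$. We do not construct wave operators for the chaotic channels,
nor do we classify the channels when $n\geq4$.

The positive results come from Theorem~\ref{thm:decay}, a power decay estimate
near a class of partially hyperbolic sets which we call thin. In
Section~\ref{sec:flow} we show that the points whose pseudo-orbits remain near a
thin set form a porous set. In Section~\ref{sec:normal} a surviving state is
localized on these points, down to a scale slightly larger than the square root
of the Planck constant. The evolution is then replaced, on small balls and for a
short logarithmic time, by its linearization. In Section~\ref{sec:linear} this
short time is shown to be enough to bring the uncertainty principle into play. No
regularity of the invariant foliations is needed. Sections~\ref{sec:absence} and
\ref{sec:AC} contain the conclusions for scattering theory, and
Section~\ref{sec:higher} the counterexample.

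\subsection{Results used from elsewhere}

We use the semiclassical calculus \cite{Zw}, cone fields and the spectral
decomposition for hyperbolic flows \cite{FH}, and the following results.

A set $S\subset\RR$ is \emph{$\nu$-porous on scales $\alpha_0$ to $\alpha_1$} if
every interval whose length $\ell$ lies in $[\alpha_0,\alpha_1]$ contains an
interval of length $\nu\ell$ disjoint from $S$. The fractal uncertainty principle
\cite{BD}, in the form for unbounded sets given in \cite[Section~2]{DJN}, states
that $\|1_{S_+}(x)1_{S_-}(hD_x)\|\le Ch^{\beta_0}$ if both sets are $\nu$-porous
on scales $h$ to $1$. Here $C,\beta_0>0$ depend only on $\nu$. By rescaling,
\begin{equation}\label{FUP}
\|1_{S_+}(x)\,1_{S_-}(hD_x)\|_{L^2(\RR)\to L^2(\RR)}
\le C(\alpha_0/\alpha_1)^{\beta_0}
\end{equation}
if $S_+$ is $\nu$-porous on scales $\alpha_0$ to $\alpha_1$ and $S_-$ is
$\nu$-porous on scales $h/\alpha_1$ to $h/\alpha_0$.

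Let $\Lambda$ be a basic set of a smooth flow, other than a fixed point. Bowen
and Ruelle \cite[Sections 4 and 5]{BR} proved that the topological pressure of
minus the logarithm of the unstable Jacobian is at most zero. They also proved
that $\Lambda$ is an attractor if and only if its basin has positive measure, and
that it is an attractor if it contains a local unstable manifold.

In Section~\ref{sec:AC} we use Conley's theorem \cite{Co} that a point which is
not chain recurrent lies in the basin of an attracting set but not in the set
itself. We also use Mourre's theorem \cite{Mo} and the minimal velocity estimate
of \cite{HSS}, which are recalled there.

\subsection{Notation}

We write $\Sigma_E=\{p=E\}$, and $S+R$ for the $R$-neighbourhood of a set $S$.
The symplectic orthogonal of a subspace $F$ is $F^\omega$. The least factor by
which a linear map $L$ stretches a vector is $\|L\|_{\min}$. A \emph{closed
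orbit} is a fixed point or a periodic orbit. A \emph{basic set} is a compact,
transitive, locally maximal hyperbolic set for the restriction of $\Phi$ to some
$\Sigma_E$, near which $dp\ne0$. Its \emph{index} is the rank of its strong
unstable bundle. Attractors and basins refer to the flow in $\Sigma_E$.

\section{The flow at infinity}\label{sec:flow}

By homogeneity,
\begin{equation}\label{conf}
(\Phi^s)^*\omega=e^{-s}\omega,\qquad \Phi^s_*H_p=e^{-s}H_p .
\end{equation}
The flow need not be complete, but it is only used near compact sets which are
invariant or forward invariant.

\subsection{Thin sets}

Let $K\subset M$ be compact and invariant. A \emph{dominant bundle} on $K$ is a
continuous invariant subbundle $E^+\subset TM|_K$, of rank $d\ge1$, which has a
continuous invariant complement $F$ such that for some $T>0$
\[
\|D\Phi^T|_{E^+_z}\|_{\min}>\max\big(1,\|D\Phi^T|_{F_z}\|\big),\qquad z\in K.
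\]
Set $E^-=F^\omega$. The form $\omega$ puts $E^-$ in duality with $E^+$, and by
\eqref{conf} the action of $D\Phi^s$ on $E^-$ is $e^{-s}$ times the inverse
transpose of its action on $E^+$. In the same way $(E^+)^\omega$ is dual to $F$,
so $E^-$ is dominant for the backward flow. Comparing rates of growth with
\eqref{conf} shows that $E^+$ and $E^-$ are isotropic.

\begin{Def}\label{def:thin}
The set $K$ is \emph{thin} if it has a dominant bundle and either
\begin{enumerate}
\item[(a)] $d=1$ and $K$ contains no complete integral curve of $E^+$ and no
complete integral curve of $E^-$, or
\item[(b)] $K$ is a single closed orbit.
\end{enumerate}
A complete integral curve is a $\cC^1$ curve, parameterized by arclength on all
of $\RR$, which is tangent to the line field.
\end{Def}

\begin{lemma}\label{lem:basic}
Let $\Lambda$ be a basic set.
\begin{enumerate}
\item[(i)] Unless $\Lambda$ is a fixed point, its index is at most $n-2$.
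\item[(ii)] If $\Lambda$ is a closed orbit and not an attractor, it is thin.
\item[(iii)] If $\Lambda$ has index one, every nonempty closed invariant subset
$K\subset\Lambda$ is thin, except when $K=\Lambda$ is an attractor.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $E^u$ be the strong unstable bundle. Under $D\Phi^{-s}$ its vectors decay
and $Z$ remains bounded, while $\omega$ is multiplied by $e^s$. Hence
$E^u\oplus\RR Z$ is isotropic. It is tangent to $\Sigma_E$, so it is orthogonal
to $H_p$. By \eqref{conf}, $H_p$ is a nonzero vector in the stable bundle. So
$E^u\oplus\RR Z\oplus\RR H_p$ is an isotropic direct sum, and its dimension is at
most $n$.

(ii) Take for $E^+$ the sum of the Floquet subspaces with the largest Lyapunov
exponent. This exponent is positive.

(iii) We may assume that $\Lambda$ is not a fixed point. Take $E^+=E^u$. Since
$dp$ is invariant, the sum of the stable bundle and $\RR Z$ extends to an
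invariant complement $F$ on which the growth is at most linear. So $E^+$ is
dominant. A complete integral curve of $E^+$ is a strong unstable manifold. If
$K$ contains one, then $\Lambda$ is an attractor by \cite{BR}. Also $K=\Lambda$,
because weak unstable manifolds are dense in a transitive attractor.

It remains to exclude arcs in $\Lambda$ tangent to $E^-$. Let $\gamma$ be such an
arc, of small length $\delta$. Write $J_s=\|D\Phi^s|_{E^+}\|$, so that
$\|D\Phi^s|_{E^-}\|$ is comparable to $e^{-s}/J_s$. For large $s$, cut
$\Phi^{-s}\gamma$ into consecutive arcs of length between $\delta$ and $2\delta$.
The lengths of their images add up to $\delta$. By the mean value theorem the
arcs therefore contain points $z_i$ with
\[
\sum_iJ_s(z_i)^{-1}\ge e^s/C .
\]
If $|i-i'|\ge2$, the arc from $z_i$ to $z_{i'}$ has length at least $\delta$, and
its image at time $s$ has length at most $\delta$. At some intermediate time its
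length is exactly $\delta$. Its endpoints are then at least $\delta/2$ apart,
since $E^-$ is uniformly continuous. So the points of even index form an
$(s,\delta/2)$-separated set, as do those of odd index. The pressure of minus the
logarithm of the unstable Jacobian is thus at least $1$, contradicting \cite{BR}.
\end{proof}

\subsection{Cones}

From here until Theorem~\ref{thm:decay}, $K$ is thin. Let $T$ be any sufficiently
large number, and set
\[
f=f_+=\Phi^T,\qquad f_-=f^{-1},\qquad \kappa_+=1,\qquad\kappa_-=e^{T/2}.
\]
Extend $E^\pm$ continuously, as isotropic bundles, to a neighbourhood of $K$.
Choose narrow open cones $\cC^\pm$ around them, and then a small compact
neighbourhood $\Omega$ of $K$ in $M$. Domination gives the following properties.

\smallskip
(C1) If $z$ and $f_\pm(z)$ are in $\Omega$, then $Df_\pm$ maps $\cC^\pm$ strictly
into itself and stretches its vectors by a factor of at least $4\kappa_\pm^2$.

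\smallskip
(C2) Suppose that $z,\dots,f^m(z)\in\Omega$, and put $L=Df^m(z)$ and
\[
\cV^+=E^+_z,\qquad \cV^-=L^{-1}E^-_{f^m(z)},\qquad
\cV^c=(\cV^+\oplus\cV^-)^\omega .
\]
The angles in the splitting $\cV^+\oplus\cV^-\oplus\cV^c$, and in its image under
$L$, are bounded below. If $L_+,L_-,L_c$ are the restrictions of $L$ and
$J=\|L_+\|_{\min}$, then
\begin{equation}\label{dom}
J\ge4^m,\qquad\|L_-\|\le1,\qquad \|L_c\|\le2^{-m}J,\qquad
\|L_c^{-1}\|\le Ce^{mT}2^{-m}J .
\end{equation}
Indeed, all the iterates of $\cV^-$ lie in $\cC^-$, so all those of
$(\cV^-)^\omega$ are close to $F$. The last inequality follows from the previous
one and \eqref{conf}. When $d=1$, the same splitting, with $\cV^\pm$ replaced by
any lines in the cones, shows that
\[
\|L^{\pm1}\|\le C|L^{\pm1}v|\quad\text{for unit vectors }v\in\cC^\pm .
\]

\smallskip
(C3) In case (a) there is an $\ell_0$ such that no curve of length $\ell_0$
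tangent to $\cC^+$, or to $\cC^-$, is contained in $\Omega$. If this failed for
all narrow cones and small neighbourhoods, the Arzel\`a--Ascoli theorem would
produce a complete integral curve in $K$.

\subsection{Chains}

Fix a compact neighbourhood $\Omega_0$ of $K$ in the interior of $\Omega$. A
\emph{$\pm$-chain} of length $N$ and error $R$ is a sequence $z_0,\dots,z_N$ with
\[
\dist(z_{i+1},f_\pm(z_i))\le R\kappa_\pm^i,\qquad
\dist(z_i,\Omega_0)\le R\kappa_\pm^i .
\]
Let $\Gamma^\pm(R,N)$ be the set of initial points of these chains. Note that
$\Gamma^\pm(R,N)+R\subset\Gamma^\pm(CR,N)$. The errors in backward chains are
allowed to grow because the Planck constant is larger at earlier times. Segments,
and differences of nearby points, are taken in the charts of a fixed finite atlas.

\begin{prop}\label{prop:porous}
There are $\nu,C_0>0$ such that the following holds whenever
$R\kappa_\pm^N\le1/C_0$ and $N\ge\log(1/R)/\log(3\kappa_\pm^2)+C_0$.

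In case \textup{(a)}, every segment tangent to $\cC^\pm$ whose length $\ell$ lies
in $[C_0R,1/C_0]$ contains a segment of length $\nu\ell$ disjoint from
$\Gamma^\pm(R,N)$.

In case \textup{(b)}, two points of $\Gamma^\pm(R,N)$ whose difference lies in
$\cC^\pm$ and has length at most $1/C_0$ are within $C_0R$ of each other.
\end{prop}

\begin{proof}
We drop the sign from $f_\pm$, $\kappa_\pm$ and $\cC^\pm$.

\emph{Case} (a). Suppose that the orbit $z_i=f^i(z)$ stays in $\Omega$ for
$i\le k$. Let $v\in\cC$ be a unit vector at $z$, and put $J_i=|Df^iv|$. By (C1)
and (C2),
\[
J_{i+1}\ge4\kappa^2J_i,\qquad \|Df^{i-j}(z_j)\|\le CJ_i/J_j .
\]
Let $z_i'$ be a sequence with $\dist(z_0',z)\le R'$ and
$\dist(z'_{i+1},f(z_i'))\le R'\kappa^i$. By Taylor's formula, the differences
$e_i=z_i'-z_i$ satisfy
\[
|e_i-Df^ie_0|\le C\sum_{j<i}\frac{J_i}{J_{j+1}}\big(R'\kappa^j+|e_j|^2\big),
\]
where the terms $R'\kappa^j$ are absent if $z'_i$ is an orbit. By induction there
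is a $\delta_1>0$ such that, if $R'J_k\le\delta_1$, then
\begin{equation}\label{gronwall}
|e_k|\le CR'J_k,\qquad\text{and}\quad |e_k-Df^ke_0|\le C(R'J_k)^2
\quad\text{for orbits}.
\end{equation}

Fix $\delta\ll\delta_1$. By (C1) and (C3), there is an $N_0$ such that every
curve of length at least $\delta$ tangent to $\cC$ has a point whose orbit leaves
$\Omega$ in fewer than $N_0$ steps.

Let $\gamma$ be the given segment and $v$ its direction. We may assume
$\gamma\subset\Omega$, since otherwise it is far from $\Omega_0$. Let $k$ be the
largest integer such that, for all $i\le k$, the curve $f^i\gamma$ lies in
$\Omega$ and has length at most $\delta$. Then
$k\le\log(1/\ell)/\log(4\kappa^2)$. Moreover some $z\in\gamma$ has an orbit which
leaves $\Omega$ by step $k+N_0$.

Apply the second estimate in \eqref{gronwall} to the point of $\gamma$ at distance
$\min(\ell/2,\delta_2/J_k)$ from $z$, where $\delta\ll\delta_2\ll\delta_1$. Its
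$k$th image is at least $\frac12\min(\ell J_k/2,\delta_2)$ from $z_k$, and at most
$\delta$ from it. Hence $\ell J_k\le4\delta$, and in particular
$\ell\kappa^k\le1$.

Now take a chain of error $R\le\nu\ell$ which starts within $\nu\ell$ of $z$. By
\eqref{gronwall} it is within $C\nu$ of $z_k$ at step $k$. Its errors in the next
$N_0$ steps are at most $\nu\ell\kappa^{k+N_0}\le C\nu$. So when the orbit of $z$
first leaves $\Omega$, the chain is within $C\nu$ of the complement of $\Omega$,
and also within $C\nu$ of $\Omega_0$. This is impossible if $\nu$ is small. The
ball of radius $\nu\ell$ about $z$ therefore misses $\Gamma^\pm(R,N)$.

\emph{Case} (b). Fix $\delta>0$ so small that (C1) holds, up to a small error,
for differences of points at distance at most $\delta$. The bundles $E^\pm$ are
transversal to the closed orbit. So, if $\Omega$ was chosen small enough, no two
of its points differ by a vector in $\cC$ with length between $\delta$ and
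$C\delta$.

Suppose that two chains differ at step $i$ by a vector in $\cC$ with length
between $C_0R\kappa^i$ and $\delta$. If $C_0$ is large, the next difference is
again in $\cC$ and is at least $3\kappa^2$ times as long. An initial difference
longer than $C_0R$ would therefore reach the forbidden range within $N$ steps.
\end{proof}

\section{Microlocal normal form on small balls}\label{sec:normal}

The coefficients of $H$ are smooth in $1/r$. After dilation by $t$, it is
therefore a semiclassical differential operator with parameter $1/t$ and principal
symbol $p$, over any compact part of the cone. In particular
\begin{equation}\label{heis}
t\big(\partial_t\Op_t(a)+i[H,\Op_t(a)]\big)=\Op_t(Za)+O(1/t).
\end{equation}
For $s_0\in[0,T]$ and $\chi\in\CIc(\Omega_0;[0,1])$ set
\begin{gather*}
t_j=e^{s_0+jT},\qquad h_j=1/t_j,\qquad U_j=e^{-i(t_{j+1}-t_j)H},\qquad
G_j=\Op_{t_j}(\chi),\\
\cT_{k,j}=G_kU_{k-1}G_{k-1}\cdots U_jG_j .
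\end{gather*}
States at time $t_j$ are always regarded in the frame dilated by $t_j$. Then
$U_j$ is, microlocally near $\Omega$, a unitary Fourier integral operator
quantizing $f$. It changes the Planck constant from $h_j$ to $e^{-T}h_j$, which
accounts for the factor in \eqref{conf}. We have $-Ch_j\le G_j\le1+Ch_j$, so the
$\cT_{k,j}$ are uniformly bounded.

Fix a small $\ep>0$. For a large integer $j_-$ put
\begin{gather*}
h=h_{j_-},\qquad m=\lceil2\ep\log_2(1/h)\rceil,\qquad j_+=j_-+m,\\
\rho=h^{1/2-\ep},\qquad\varrho=h^{9/20}.
\end{gather*}
Finitely many factors $C^m$ occur below, with $C$ depending only on the flow. We
take $\ep$ so small that each is at most $h^{-1/100}$, and that $m\le j_-/2$. Let
\[
N_+=\lceil\log(1/h)\rceil,\qquad N_-=\lfloor2j_-/3\rfloor,\qquad
\Gamma^\pm(R)=\Gamma^\pm(R,N_\pm).
\]
Since $h$ is comparable to $e^{-j_-T}$, the hypotheses of
Proposition~\ref{prop:porous} hold for $\rho\le R\le h^{0.48}$ when $h$ is small.

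Let $\varphi_z$ denote the normalized Gaussian wave packet at $z$, for the Planck
constant of the time in question. A bounded family $u$, supported in a fixed
compact set modulo $O(h^\infty)$, is \emph{concentrated} on a bounded set
$S=S(h)$ if, in each chart,
\[
\int_{z\notin S}|\langle\varphi_z,u\rangle|^2\,dz=O(h^\infty).
\]
All such bounds are uniform in the base points and unit vectors which occur.

\begin{lemma}\label{lem:conc}
Let $j\le j_-/3$ and $k\ge j_++N_+$. If $u$ and $u'$ are unit vectors, then
$\cT_{j_-,j}u$ is concentrated on $\Gamma^-(C\rho)$ and $\cT_{k,j_+}^*u'$ is
concentrated on $\Gamma^+(C\rho)$.
\end{lemma}

\begin{proof}
Put $\rho_i=h_i^{1/2-\ep}$. Indicator functions mollified on the scale $\rho_i$
form a bounded set in the symbol class $S_{1/2-\ep}$. By Egorov's theorem in this
class, $G_{i+1}U_i$ maps a family concentrated on $S$ to one concentrated on
\[
(f(S)+C\rho_i)\cap(\Omega_0+C\rho_i).
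\]
The new remainder is at most $C$ times the old one plus $O(h_i^\infty)$,
uniformly in $S$.

Apply this to the last $N_-$ factors of $\cT_{j_-,j}$. There are $O(\log(1/h))$
of them and each has $h_i\le Ch^{1/3}$, so the total remainder is $O(h^\infty)$.
Since $\rho_{j_--i}\le\rho\kappa_-^i$, each point of the resulting set starts a
backward chain of error $C\rho$. The argument for the adjoint is the same, with
$\rho_i\le\rho$.
\end{proof}

It remains to describe the middle factor in
\begin{equation}\label{factor}
\cT_{k,j}=\cT_{k,j_+}W\cT_{j_-,j},\qquad
W=U_{j_+-1}G_{j_+-1}\cdots G_{j_-+1}U_{j_-}.
\end{equation}
Suppose that $z,\dots,f^m(z)\in\Omega$. In charts at $z$ and $f^m(z)$, the affine
approximation to $f^m$ at $z$ is quantized by a unitary operator $\cM_z$ on
$L^2(\RR^n)$, a product of metaplectic operators and phase space translations. It
intertwines exactly the Weyl quantizations with Planck constants $h$ and
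$h_{j_+}$. The next lemma is a version of the familiar propagation of wave packets
for short logarithmic times \cite{CR}.

\begin{lemma}\label{lem:linear}
Let $\Theta$ be the Weyl quantization of a symbol which is supported within
$C\varrho$ of $z$, and whose derivatives of order $i$ are $O(\varrho^{-i})$. Then
there is a constant $c$, with $|c|\le1$, such that
\[
\|W\Theta-c\,\cM_z\Theta\|\le Ch^{1/4}.
\]
The ranges of both operators are concentrated within $C^m\varrho$ of $f^m(z)$.
\end{lemma}

\begin{proof}
Consider one step, and centre the charts at the corresponding points of the
orbit. Compose $U_i$ with the inverse of the quantization of its linearization.
The result is a Fourier integral operator whose canonical transformation is the
identity to first order at the origin. Near the origin it therefore has the kernel
\[
(2\pi h_i)^{-n}\int e^{i((x-x')\cdot\theta+S(x,\theta))/h_i}\,
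a(x,\theta;h_i)\,d\theta,\qquad S=O(|(x,\theta)|^3),
\]
with $|a(0)|=1+O(h_i)$.

Restrict to a ball of radius $\varrho'\in[\varrho,h^{0.44}]$. There
$e^{iS/h_i}a-a(0)$ is $\varrho'^3/h_i$ times a symbol whose derivatives of order
$l$ are $O(\varrho'^{-l})$. By the Calder\'on--Vaillancourt theorem, on states
concentrated in this ball $U_i$ agrees with a unimodular multiple of its
linearization up to $O(\varrho'^3/h_i)$. On the same states a factor $G_i$ acts
as a scalar in $[0,1]$, up to $O(\varrho')$.

By the exact Egorov theorem, the linearized evolution of the range of $\Theta$ is
concentrated after $l$ steps in a ball of radius $C^l\varrho\le h^{0.44}$. Since
$h_i\ge h^{1.01}$, each step contributes an error $O(h^{0.31})$, and there are
$m$ steps. The last assertion follows as in Lemma~\ref{lem:conc}.
\end{proof}

\section{The linear model}\label{sec:linear}

We first record how a Weyl operator affects concentration.

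\begin{lemma}\label{lem:weyl}
Use a Planck constant $h'\in[h^2,h]$ on $\RR^n$, and let $R\ge\rho$. Suppose that
$\alpha$ has bounded support, that its derivatives of order $i$ are $O(D^i)$, and
that $h'D\le Ch^\ep R$. If $u$ is concentrated on $S$, then $\Op^w(\alpha)u$ is
concentrated on $(S+CR)\cap(\supp\alpha+CR)$.
\end{lemma}

\begin{proof}
Up to a factor of modulus one, and a sign in the phase,
\[
\langle\varphi_z,\Op^w(\alpha)\varphi_{z'}\rangle
=(\pi h')^{-n}\int\alpha(\zeta)\,e^{-|\zeta-(z+z')/2|^2/h'}
e^{i\omega(z-z',\zeta)/h'}\,d\zeta .
\]
This is negligible if $(z+z')/2$ is farther than $R$ from $\supp\alpha$, since
$\sqrt{h'}\le h^\ep R$. Each integration by parts gains a factor
$C\max(h'D,\sqrt{h'})/|z-z'|\le Ch^\ep R/|z-z'|$. So it is also negligible if
$|z-z'|\ge R$. The lemma follows from the reproducing formula for wave packets.
\end{proof}

\begin{prop}\label{prop:linear}
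Let $z,\dots,f^m(z)\in\Omega$. Suppose that $u$ is concentrated on the part of
$\Gamma^-(C\rho)$ within $h^{2/5}$ of $z$, and that $\cM_zu'$ is concentrated on
the part of $\Gamma^+(C\rho)$ within $h^{2/5}$ of $f^m(z)$. Then
\[
|\langle u',u\rangle|\le Ch^{\beta_1}\|u\|\,\|u'\|+O(h^\infty),
\]
where $\beta_1>0$ is independent of $z$.
\end{prop}

\begin{proof}
Translate $z$ and $f^m(z)$ to the origin. At both ends use linear symplectic
coordinates $\zeta=(\zeta^+,\zeta^-,\zeta^c)$ adapted to the splitting in (C2),
with $\zeta^+\in\RR^d$ a position variable and $\zeta^-$ its momentum. These
changes of coordinates are uniformly bounded, and
$L=L_+\oplus L_-\oplus L_c$. Define $R$ by
\begin{equation}\label{R}
R^2=2^{-m/2}Jh .
\end{equation}
Since $2^{-m/2}\le h^\ep$ and $4^m\le J\le C^m$, we have $\rho\le R\le h^{0.49}$.

With $\vartheta$ denoting standard cutoffs to the unit ball, let
\[
\alpha(\zeta)=\vartheta(\zeta^+/R)\,\vartheta(\zeta^c/R)\,
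\vartheta(L_-\zeta^-/R)\,\vartheta(L_c\zeta^c/R).
\]
The support of $\alpha$ is within $CR$ of the $\zeta^-$-axis, and its image under
$L$ is within $CR$ of the $\zeta^+$-axis. By \eqref{dom}, each derivative of
$\alpha$ costs at most $C2^{-m}J/R$, and each derivative of $\alpha\circ L^{-1}$
costs at most $Ce^{mT}2^{-m}J/R$. The Planck constants at the two ends are $h$
and $e^{-mT}h$. In both cases the product of the Planck constant with this cost
is at most
\[
C2^{-m}Jh/R=C2^{-m/2}R\le Ch^\ep R .
\]
So Lemma~\ref{lem:weyl} applies at both ends.

Put $\Pi_\lambda=\Op^w(\alpha(\cdot-\lambda))$ for $\lambda\in\RR^{2n}$. The
operator $\int\Pi_\lambda^*\Pi_\lambda\,d\lambda$ commutes with all phase space
translations. It is therefore a scalar, namely $c_\alpha=\int\alpha^2$. Thus
\begin{equation}\label{frame}
\langle u',u\rangle=c_\alpha^{-1}\int\langle\Pi_\lambda u',\Pi_\lambda u\rangle
\,d\lambda,\qquad \|u\|^2=c_\alpha^{-1}\int\|\Pi_\lambda u\|^2\,d\lambda .
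\end{equation}
The constant $c_\alpha$ is bounded below by a power of $h$, and the region
$|\lambda|\geq1$ contributes $O(h^\infty)$.

Fix $\lambda$. For a large constant $C_1$, and within $2h^{2/5}$ of the origin,
define the slices
\begin{align*}
S_-&=\{\zeta^-:(\lambda^+,\zeta^-,\lambda^c)\in\Gamma^-(C_1R)\},\\
S_+'&=\{\zeta^+:(\zeta^+,L_-\lambda^-,L_c\lambda^c)\in\Gamma^+(C_1R)\},
\end{align*}
and put $S_+=L_+^{-1}S'_+$. By Lemma~\ref{lem:weyl}, $\Pi_\lambda u$ is
concentrated on points which are within $CR$ of $\Gamma^-(C\rho)$ and whose
coordinates $\zeta^+,\zeta^c$ are within $CR$ of $\lambda^+,\lambda^c$. The
$\zeta^-$ coordinate of such a point lies in $S_-$, with a margin of $R$.
Consequently
\[
\Pi_\lambda u=1_{S_-}(hD_{\zeta^+})\Pi_\lambda u+O(h^\infty).
\]
The same argument applies to
$\cM_z\Pi_\lambda u'=(\cM_z\Pi_\lambda\cM_z^*)\cM_zu'$ at the other end. Since
$\cM_z$ transforms the position variable $\zeta^+$ exactly by $L_+$, it gives
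\[
\Pi_\lambda u'=1_{S_+}(\zeta^+)\Pi_\lambda u'+O(h^\infty).
\]

The two slices are tangent to $\cC^-$ and $\cC^+$ respectively, so
Proposition~\ref{prop:porous} applies to them. In case (a), $S_-$ and $S_+'$ are
porous on scales $CR$ to $2^{m/2}R$. By \eqref{R} we have $2^{m/2}R=hJ/R$. So
$S_+$ is porous on scales
\[
\alpha_0=CR/J\quad\text{to}\quad\alpha_1=h/(CR),
\]
and $S_-$ is porous on scales $h/\alpha_1$ to $h/\alpha_0$. Since
$\alpha_0/\alpha_1=C^22^{-m/2}\le C^2h^\ep$, \eqref{FUP} gives
\begin{equation}\label{gain}
\|1_{S_+}(\zeta^+)1_{S_-}(hD_{\zeta^+})\|\le Ch^{\beta_1}.
\end{equation}
In case (b), $S_-$ has diameter at most $CR$ and $S_+$ has diameter at most
$CR/J$. The Hilbert--Schmidt norm on $L^2(\RR^d)$ is then at most
$C(R^2/Jh)^{d/2}\le Ch^{\ep d/2}$, so \eqref{gain} holds again.

Insert \eqref{gain} in the first formula of \eqref{frame}. The Cauchy--Schwarz
inequality and the second formula complete the proof.
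\end{proof}

\section{Absence and existence of channels}\label{sec:absence}

\begin{thm}\label{thm:decay}
Let $K$ be thin, and let $T$ and $\Omega_0$ be as above. There is a $\beta>0$ such
that, for each $\chi\in\CIc(\Omega_0;[0,1])$ and each fixed large $j$,
\[
\|\cT_{k,j}\|=O(t_k^{-\beta})\quad\text{as }k\to\infty .
\]
\end{thm}

\begin{proof}
Take $j_-=\lfloor k/(T+2)\rfloor$. For large $k$ the hypotheses of
Lemma~\ref{lem:conc} hold, and $h$ is comparable to a fixed power of $1/t_k$. For
unit vectors $u,u'$ put $v=\cT_{j_-,j}u$ and $w=\cT_{k,j_+}^*u'$. By
\eqref{factor} we must bound $\langle w,Wv\rangle$ by a positive power of $h$.

Choose real cutoffs $\vartheta_l$, adapted to balls of radius $\varrho$ with
centres $z_l$ and bounded overlap, such that $\sum\vartheta_l^2=1$ near
$\Omega_0$. Let $\Theta_l$ be their Weyl quantizations in charts. The calculus
gives
\begin{equation}\label{boxes}
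\langle w,Wv\rangle=\sum_l\langle\Theta_lW^*w,\Theta_lv\rangle+O(h/\varrho^2),
\qquad\sum_l\|\Theta_l\,\cdot\,\|^2\le C\|\cdot\|^2,
\end{equation}
and $h/\varrho^2=h^{1/10}$. If the orbit of $z_l$ leaves $\Omega$ within $m$
steps, the corresponding term is $O(h^\infty)$, since $C^m\varrho\to0$.

For the other terms, Lemma~\ref{lem:linear} gives
\[
\Theta_lW^*w=u_l'+e_l,\qquad u_l'=\bar c_l\,\Theta_l\cM_{z_l}^*w,\qquad
\|e_l\|\le Ch^{1/4}\|\tilde\Theta_lw\|+O(h^\infty).
\]
Here $\tilde\Theta_l$ microlocalizes to a ball of radius $C^m\varrho$ about
$f^m(z_l)$. These balls overlap at most $C^m$ times, for a larger $C$. Therefore
\[
\sum\|e_l\|^2\le C^mh^{1/2}\le h^{1/4},
\]
and, by \eqref{boxes}, $\sum\|u_l'\|^2\le C$.

By Lemmas~\ref{lem:conc} and \ref{lem:weyl}, $\Theta_lv$ is concentrated on the
part of $\Gamma^-(C\rho)$ within $h^{2/5}$ of $z_l$. The operator
$\cM_{z_l}\Theta_l\cM_{z_l}^*$ has a Weyl symbol whose derivatives each cost at
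most $C^m/\varrho$. So the same lemmas show that $\cM_{z_l}u_l'$ is concentrated
on the part of $\Gamma^+(C\rho)$ within $h^{2/5}$ of $f^m(z_l)$. Apply
Proposition~\ref{prop:linear} to each pair, and sum using the Cauchy--Schwarz
inequality. This gives
\[
|\langle w,Wv\rangle|\le C(h^{\beta_1}+h^{1/8}+h^{1/10}).\qedhere
\]
\end{proof}

We now pass from the truncated evolution to the true one. Call $z\in M$
\emph{transient for} $\psi$ if there is an $a\in\CIc(M)$ with $a(z)\ne0$ and
\begin{equation}\label{transient}
\int^\infty\|\Op_t(a)\psi(t)\|^2\,\frac{dt}t<\infty .
\end{equation}
The transient points form an open set, which is invariant by Egorov's theorem. By
ellipticity, \eqref{transient} holds for every $a$ compactly supported in this
set. By Fubini's theorem, \eqref{transient} implies that
$\sum_j\|\Op_{t_j}(a)\psi(t_j)\|^2<\infty$ for almost every $s_0$.

\begin{cor}\label{cor:absence}
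Let $K$ and $\chi$ be as in Theorem~\ref{thm:decay}. If every point of
\[
Q_\chi=\supp(1-\chi)\cap f^{-1}(\supp\chi)
\]
is transient for $\psi$, then $G_k\psi(t_k)\to0$ for almost every $s_0$. In
particular, a thin set carries no quantum channel.
\end{cor}

\begin{proof}
Write $\psi_i=\psi(t_i)$. For a unit vector $w$, put $w_i=U_i^*\cT_{k,i+1}^*w$.
Telescoping gives
\[
\langle w,G_k\psi_k-\cT_{k,j}\psi_j\rangle
=\sum_{i=j}^{k-1}\langle(1-G_i)w_i,\psi_i\rangle .
\]
We have $\|w_{i-1}\|=\|G_iw_i\|$ and $G_i^2+(1-G_i)^2\le1+Ch_i$. It follows that
$\sum_i\|(1-G_i)w_i\|^2\le C$.

The vector $(1-G_i)w_i$ is microlocalized on $Q_\chi$. Let $a$ be equal to $1$
near $Q_\chi$ and supported in the transient set. In the sum, $\psi_i$ may then be
replaced by $\Op_{t_i}(a)\psi_i$, with an error $O(h_i)$. By
Theorem~\ref{thm:decay},
\[
\limsup_{k\to\infty}\|G_k\psi_k\|\le
C\Big(\sum_{i\ge j}\|\Op_{t_i}(a)\psi_i\|^2\Big)^{1/2}+Ch_j .
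\]
For almost every $s_0$ the right side tends to zero as $j\to\infty$.

Finally, suppose that $\psi$ and $\chi_0$ are as in Definition~\ref{def:channel},
with $\cO$ the interior of $\Omega_0$. Choose $\chi=1$ near $\supp\chi_0$. Then
$Q_\chi$ is transient, so $G_k\psi_k\to0$ for almost every $s_0$. Also
$(1-G_k)\psi_k\to0$ for almost every $s_0$. Hence $\psi=0$.
\end{proof}

For the converse we use trapping regions. Suppose that $\sigma\in\CIc(M;[0,1])$,
that $S>0$, and that the flow is defined on $\supp\sigma$ up to time $S$. We call
$\sigma$ a \emph{trapping function} at energy $E$ if, for some open interval
$I\ni E$,
\begin{equation}\label{trap}
\sigma=1\quad\text{near }\Phi^S\big(\supp\sigma\cap p^{-1}(\bar I)\big).
\end{equation}
By compactness it suffices to check this on $\Sigma_E$. An attractor in $\Sigma_E$
has trapping functions which equal $1$ near it, and for which
$\bigcup_{0\le s\le S}\Phi^s(\supp\sigma)$ lies in any given neighbourhood.

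\begin{prop}\label{prop:exist}
Let $\Lambda\subset\Sigma_E$ be an attractor, $\cO$ a neighbourhood of $\Lambda$
in $M$, and $I\ni E$ an open interval. There are $0\ne\psi\in\Ran1_I(H)$ and
$\chi\in\CIc(\cO)$ such that $(1-\Op_t(\chi))\psi(t)=O(t^{-\infty})$.
\end{prop}

\begin{proof}
Choose a trapping function whose forward images up to time $S$ lie in $\cO$, and
shrink $I$ so that \eqref{trap} holds. Define $t_j$, $U_j$ and $G_j$ using $S$ and
$\sigma$ in place of $T$ and $\chi$. Let $\zeta\in\CIc(I)$ satisfy $\zeta(E)=1$.
The operator $\zeta(H)$ is pseudodifferential and commutes with $U_j$. By
\eqref{trap},
\[
\zeta(H)(1-G_{j+1})U_jG_j=O(h_j^\infty).
\]
Let $u_k=\zeta(H)\cT_{k,j}\varphi_z$, with $z\in\Lambda$ and $j$ large. Then
$u_{k+1}=U_ku_k+O(h_k^\infty)$. So $e^{it_kH}u_k$ converges to a vector $\psi$,
and $\psi(t_k)=u_k+O(h_k^\infty)$. The norm of $\psi$ tends to $1$ as
$j\to\infty$. Egorov's theorem gives the localization at the intermediate times.
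\end{proof}

\begin{thm}\label{thm:main}
Let $\Lambda$ be a basic set. Suppose that $n\le3$, or more generally that
$\Lambda$ is a closed orbit or has index at most one. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Lambda$ carries a quantum channel.
\item[(ii)] $\Lambda$ is an attractor.
\item[(iii)] The classical basin of $\Lambda$ has positive Liouville measure.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma~\ref{lem:basic}(i), the second hypothesis includes the first. A basic
set of index zero is an attracting closed orbit. So if $\Lambda$ is not an
attractor it is thin, by Lemma~\ref{lem:basic}, and Corollary~\ref{cor:absence}
shows that it carries no channel. Proposition~\ref{prop:exist} gives the converse.
The equivalence of (ii) and (iii) is in \cite{BR}, and for fixed points it follows
from the stable manifold theorem.
\end{proof}

\section{Asymptotic completeness}\label{sec:AC}

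An energy $E$ is \emph{non-trapping} if there is a smooth function $b$ on $M$,
homogeneous of degree one under the dilations, with $H_pb>0$ on $\Sigma_E$. If
$E>\max_{\partial X}(V+|A|^2)$ one may take $b=r\xi$. For the operators of
\cite{HMV2}, every energy which is not a critical value of $V|_{\partial X}$ is
non-trapping. One then takes $b=r\xi-\delta\,\eta\cdot\nabla_yV$ with $\delta$
small, as in \cite{ACH}.

Fix a non-trapping energy $E$. Choose a compact interval $I_0$, with $E$ in its
interior, on whose preimage $H_pb\ge2c>0$. We have $Zb=H_pb-b$ and $Zr=H_pr-r$.
For large $C_2$ the compact set
\[
\cK=\{p\in I_0,\ b\ge c,\ r\le C_2\}
\]
is therefore forward invariant, and the flow enters it across its boundary in each
shell. It contains every compact invariant set in these shells. Let $\cR$ be the
chain recurrent set of $\Phi$ in $\cK\cap\Sigma_E$. The condition that $\cR$ be
hyperbolic is the usual one of Axiom~A with no cycles. When it holds, $\cR$ is a
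finite disjoint union of basic sets.

For an open interval $I$ whose closure is interior to $I_0$, let $\cH_I$ be the
orthocomplement of the eigenfunctions in $\Ran1_I(H)$. Points outside
$p^{-1}(\bar I)$ are transient for every $\psi\in\cH_I$.

\begin{lemma}\label{lem:velocity}
If $a\in\CIc(M)$ equals $1$ near $\cK$, then $(1-\Op_t(a))\psi(t)\to0$ for every
$\psi\in\cH_I$.
\end{lemma}

\begin{proof}
Let $B$ be a self-adjoint scattering pseudodifferential operator whose symbol is
$b$ times an energy cutoff equal to $1$ near $I_0$. All iterated commutators of
$H$ with $B$ are bounded. The inequality $H_pb\ge2c$ gives a Mourre estimate on
$I$ with constant $2c$, modulo compact operators. By \cite{Mo} there are only
finitely many eigenvalues in $I$. Away from them the estimate is strict on small
intervals, with any constant less than $2c$.

The minimal velocity estimate \cite{HSS} then gives $1_{\{B\le ct\}}\psi(t)\to0$
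for a dense set of $\psi\in\cH_I$, and hence for all of them. Since $|b|\le Cr$,
this also confines the state to $r\ge c't$. The standard maximal velocity bound
confines it to $r\le C_2t$. In the remaining region, smooth functions of $B/t$ and
of $H$ are semiclassical pseudodifferential operators, and the lemma follows.
\end{proof}

Given a trapping function, take $\zeta\in\CIc(I;[0,1])$ equal to $1$ near $E$,
with $I$ as in \eqref{trap}, and set
\begin{equation}\label{theta}
\theta=\frac{\zeta(p)}S\int_0^S\sigma\circ\Phi^{-s}\,ds .
\end{equation}
This function has compact support, and
$Z\theta=\zeta(p)(\sigma-\sigma\circ\Phi^{-S})/S\ge0$. For each attractor
$\Lambda\subset\Sigma_E$ we obtain in this way a function $\theta_\Lambda$ which
equals $1$ near $\Lambda$ and is supported as close to it as we please.

\begin{lemma}\label{lem:monotone}
For $\theta$ as in \eqref{theta}, the operators $e^{itH}\Op_t(\theta)e^{-itH}$
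have a strong limit, which commutes with $H$. There is an open set, containing
$(\cK\cap\Sigma_E)\setminus\cR$, whose points are transient for every $\psi\in L^2$.
\end{lemma}

\begin{proof}
By the sharp G\aa rding inequality, $Y_t=\Op_t(Z\theta)+C/t$ is nonnegative.
Integrating \eqref{heis} gives
\[
\int^\infty\langle\psi(t),Y_t\psi(t)\rangle\,\frac{dt}t\le C\|\psi\|^2 .
\]
The Cauchy--Schwarz inequality for $Y_t$ now gives the strong limit. It commutes
with $e^{it'H}$ because $\Op_{t+t'}(\theta)-\Op_t(\theta)\to0$. The same bound
shows that the points where $Z\theta>0$ are transient for every $\psi$.

Let $z\in(\cK\cap\Sigma_E)\setminus\cR$. By invariance of the transient set we may
assume that $z$ is interior to $\cK$. By Conley's theorem, $z$ is in the basin of
an attracting set of $\Sigma_E$ to which it does not belong. Choose $\sigma$ equal
to $1$ near $z$ and near that set, with $\supp\sigma\cap\Sigma_E$ in the basin.
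For large $S$ it is a trapping function and $z\notin\Phi^S(\supp\sigma)$. Then
$Z\theta(z)>0$.
\end{proof}

\begin{thm}[Asymptotic completeness]\label{thm:AC}
Suppose that $E$ is non-trapping and $\cR$ is hyperbolic. Suppose also that
$n\le3$, or more generally that each basic set in $\cR$ is a closed orbit or has
index at most one. Then there is an open interval $I\ni E$ on which the operators
\[
P_\Lambda=\operatorname*{s-lim}_{t\to\infty}\,
e^{itH}\Op_t(\theta_\Lambda)e^{-itH}\big|_{\cH_I},
\]
indexed by the attractors $\Lambda\subset\cR$, are nonzero orthogonal projections
commuting with $H$, and
\begin{equation}\label{AC}
\cH_I=\bigoplus_{\Lambda\text{ attractor}}\Ran P_\Lambda .
\end{equation}
Moreover, if $a\in\CIc(M)$ does not vanish identically on the attractor $\Lambda$,
then $I$ can be chosen so that
\begin{equation}\label{visit}
\int^\infty\|\Op_t(a)\psi(t)\|^2\,\frac{dt}t=\infty
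\quad\text{for all }0\ne\psi\in\Ran P_\Lambda .
\end{equation}
\end{thm}

\begin{proof}
By Lemma~\ref{lem:basic}, each basic set $\Lambda'\subset\cR$ which is not an
attractor is thin. For each of these choose a cutoff $\chi_{\Lambda'}$ as in
Theorem~\ref{thm:decay}, equal to $1$ near $\Lambda'$, using a common $T$. Arrange
that these cutoffs and the $\theta_\Lambda$ have small, disjoint supports.

Let $Q$ be the union of the sets $Q_{\chi_{\Lambda'}}$ and of the set of points of
$\cK$ near which none of the cutoffs is identically $1$. Then $Q$ is compact, and
$Q\cap\Sigma_E$ lies in $\cK\setminus\cR$. By Lemma~\ref{lem:monotone}, if $I$ is
small then every point of $Q$ is transient for every $\psi\in\cH_I$.

Fix such a $\psi$, and take $s_0$ outside a null set. Then
$\Op_{t_k}(\chi_{\Lambda'})\psi(t_k)\to0$ by Corollary~\ref{cor:absence}. The same
holds for symbols supported close to $Q$. With Lemma~\ref{lem:velocity} this gives
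\[
\psi(t_k)-\sum_\Lambda\Op_{t_k}(\theta_\Lambda)\psi(t_k)\to0 .
\]
The limits $P_\Lambda$ exist by Lemma~\ref{lem:monotone}, so $\sum P_\Lambda=1$ on
$\cH_I$. They are self-adjoint, and their products in pairs vanish because the
supports are disjoint. Hence they are projections and \eqref{AC} holds. Each is
nonzero by Proposition~\ref{prop:exist}, applied with $\cO$ inside
$\{\theta_\Lambda=1\}$. The state constructed there escapes to infinity, so it is
orthogonal to the eigenfunctions.

For the last statement, let $K$ be the set of points of $\Lambda$ whose orbits do
not meet $\{a\neq0\}$. This is a proper closed invariant subset of $\Lambda$. If
it is not empty, then $\Lambda$ is not a closed orbit. So $\Lambda$ has index one,
and $K$ is thin by Lemma~\ref{lem:basic}(iii). Choose $\chi$ as in
Theorem~\ref{thm:decay}, equal to $1$ near $K$ and supported where
$\theta_\Lambda=1$. If $K$ is empty take $\chi=0$.

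Consider the compact set $Q_\chi\cup\supp(\theta_\Lambda-\chi)$. Each of its
points in $\Sigma_E$ lies either outside $\cR$ or in $\Lambda\setminus K$. If $I$
is small, depending only on $a$, this set is therefore transient for every
$\psi\in\cH_I$ for which the integral in \eqref{visit} is finite. For such a
$\psi$, Corollary~\ref{cor:absence} gives
$\Op_{t_k}(\theta_\Lambda)\psi(t_k)\to0$, that is, $P_\Lambda\psi=0$.
\end{proof}

\section{Higher dimensions}\label{sec:higher}

\subsection{An unstable set which carries a channel}

When $n\ge4$, the dimension count in Lemma~\ref{lem:basic}(i) leaves room for a
second unstable direction. A basic set can then contain complete leaves in the
dominant direction and still fail to attract. The example below uses Ma\~n\'e's
device \cite{Ma} of placing a given flow on the zero section of a convex
Hamiltonian. It is similar in spirit to Kelmer's scarring on invariant
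manifolds \cite{Ke}.

\begin{thm}\label{thm:counter}
For each $n\ge4$ there is an operator \eqref{H}, with $A=0$ and $V=0$, which has
at every energy $E>0$ a basic set $\Lambda_E$ with the following properties.
\begin{enumerate}
\item[(i)] $\Lambda_E$ is not an attractor, and its classical basin has Liouville
measure zero.
\item[(ii)] $\Lambda_E$ carries a quantum channel.
\end{enumerate}
For $n\ge6$ there is an operator \eqref{H} on $\RR^n$, with $A=0$, which has the
same properties.
\end{thm}

\begin{proof}
Let $Y$ be the mapping torus of an orientation preserving hyperbolic automorphism
of $\mathbb T^{n-2}$. Let $\Xi$ be the suspension vector field, multiplied by a
constant so large that all its nonzero Lyapunov exponents have absolute value
greater than $1$. Give $Y$ a metric for which $\Xi$ is divergence free. On
$\RR\times Y$, compactified at both ends, let
\[
g=dr^2+\langle r\rangle^2\,\big|dy-\langle r\rangle^{-1}\Xi\,dr\big|^2 .
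\]
This is a smooth metric on the scattering tangent bundle. On the end $r>0$,
\[
p=(\xi+\Xi\cdot\eta/r)^2+|\eta|^2/r^2 .
\]
The set $\Lambda_E=\{\eta=0,\ \xi=\sqrt E,\ r=2\sqrt E\}$ is invariant, and on it
$Z=\Xi$.

Use $(r,y,\eta)$ as coordinates on $\Sigma_E$ near $\Lambda_E$. The linearized
flow is triangular. Its diagonal blocks are the linearization of $\Xi$, the
contraction of $r-2\sqrt E$ at rate $1$, and
\begin{equation}\label{eta}
\dot\eta=-\eta-(D\Xi)^T\eta .
\end{equation}
The exponents of \eqref{eta} are the numbers $-1-\lambda$, where $\lambda$ runs
over the exponents of $\Xi$. None is zero, and some are positive. Hence
$\Lambda_E$ is hyperbolic and is not an attractor.

The set $\eta=0$ is invariant. So, along an orbit which stays near $\Lambda_E$ for
all time, $\eta$ satisfies a homogeneous linear equation which is a small
perturbation of \eqref{eta}. This equation has no nonzero bounded solution. It
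follows that $\eta=0$, and then that $r=2\sqrt E$. Thus $\Lambda_E$ is locally
maximal. It is transitive, so it is a basic set, and (i) follows from \cite{BR}.

The volume form of $g$ is $\langle r\rangle^{n-1}dr\,dy$, and the gradient of a
function $u(r)$ is $u'(\partial_r+\langle r\rangle^{-1}\Xi)$. Since $\Xi$ is
divergence free,
\[
Hu=-\langle r\rangle^{1-n}\partial_r\big(\langle r\rangle^{n-1}\partial_ru\big).
\]
So the functions of $r$ alone reduce $H$. On them it is unitarily equivalent to
$-\partial_r^2+O(\langle r\rangle^{-2})$ on $L^2(\RR)$. Take a free wave on the
line whose Fourier transform is smooth and supported close to $\sqrt E$. By Cook's
method there is a solution $\psi(t)$ which differs from it by $O(1/t)$ in norm. By
non-stationary phase, the free wave is microlocalized in any given neighbourhood
of $\Lambda_E$, up to $O(t^{-\infty})$. This proves (ii).

For the Euclidean example take $\dim Y=3$. Then $Y$ embeds in $\RR^5$ \cite{Hi},
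necessarily with trivial normal bundle. For $n\ge6$ it therefore embeds in
$\mathbb S^{n-1}$ with trivial normal bundle. So $\RR^n$ contains an open cone
which is identified, compatibly with dilations, with
\[
\{(r,y,x'):y\in Y,\ x'\in\RR^{n-4},\ |x'|<\delta r\}.
\]
For large $r$ give it the metric $dr^2+|r\,dy-\Xi\,dr|^2+|dx'|^2$ and the
potential $|x'|^2/r^2$. Extend both to $\RR^n$ as classical symbols of order zero.

The additional variables are contracted, as at any nondegenerate minimum of a
potential of order zero. So the copy of $\Lambda_E$ at $x'=0$ is again a
non-attracting basic set. On functions independent of $y$, the operator is
conjugate in this cone to
\[
-\partial_r^2-\partial_{x'}^2+|x'|^2/r^2+\mathrm{const}/r^2 .
\]
Extend this to an operator of the form \eqref{H} on $\RR^{n-3}$. It has an
attracting fixed point at $x'=0$. Proposition~\ref{prop:exist} provides solutions
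microlocalized near that point up to $O(t^{-\infty})$. Cutting them off inside the
cone and applying Cook's method proves (ii) in this case too.
\end{proof}

\subsection{Comparison with earlier results}

Suppose that $H$ is as in \cite{HMV2}, with $V|_{\partial X}$ a Morse function,
and that $E$ is not a critical value. Then $\cR$ consists of the outgoing radial
points, and the attractors are those over the local minima. Theorem~\ref{thm:AC}
applies in every dimension, and recovers the absence of $L^2$ channels at the
other critical points. It does not recover the parameterization of the
generalized eigenfunctions, which in \cite{HMV2} depends on a normal form at each
radial point.

At a fixed point, Corollary~\ref{cor:absence} requires only that the linearization
have an eigenvalue with positive real part. For the operators \eqref{H} it
therefore gives the conclusion of \cite[Theorem~1.1]{HS2} without the
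hyperbolicity and non-resonance hypotheses made there. In particular it covers
the two parameter values excluded from the Riemannian example in the introduction
to that paper. Theorem~\ref{thm:counter} shows that this conclusion does not
extend from fixed points to all hyperbolic sets when $n\geq4$.

\end{document}
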